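\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\W}{\operatorname{W}}
\newcommand{\PE}{\operatorname{PE}}
\newcommand{\Cl}{\operatorname{Cl}}
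\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rh}{R_f^{\mathrm{hor}}}
\newcommand{\Rv}{R_f^{\mathrm{ver}}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Dynamical Iitaka theory]{Dynamical Iitaka theory of the ramification divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a surjective endomorphism of a klt Mori fibre space splits as a product on a quasi-\'etale cover whenever its first dynamical degree exceeds that of the base. This extends the structure theorems of Meng, Wang and Yang to an arbitrary base, and it fails for log canonical singularities. For every surjective endomorphism of a normal projective variety, we prove that the dynamical Iitaka fibration of the ramification divisor has an int-amplified base. This answers a question of Meng and Zhang.
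\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$. By the Lefschetz principle, the theorems below then hold over every algebraically closed field of characteristic zero.

\subsection{The dynamical Iitaka fibration of the ramification divisor}
Let $f$ be a surjective endomorphism of a normal projective variety $X$, with ramification divisor $R_f$. The first dynamical degree $\delta_f$ is the spectral radius of $f^*$ on $\N^1(X)$. We call $f$ \emph{$q$-polarized} if $f^*H\sim qH$ for an ample divisor $H$ and an integer $q>1$. We call it \emph{int-amplified} if $f^*H-H$ is ample for some ample $H$. A dominant rational map $X\dashrightarrow Y$ is \emph{$f$-equivariant} if $f$ induces an endomorphism $f|_Y$ of $Y$.

To an effective divisor $E$, Meng and Zhang \cite{MZ23} attach an equivariant map, the \emph{$f$-Iitaka fibration} of $E$. It is a distinguished model of the Iitaka fibration of $E+f^*E+\dots+(f^s)^*E$ for large $s$. Two questions, both posed for smooth $X$, guide the case $E=R_f$.

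\begin{question}[{\cite[Question 1.1]{MWY25}}]\label{q1}
Let $X\dashrightarrow Z$ be the $f$-Iitaka fibration of $R_f$. If $\dim Z>0$, is $\delta_{f|_Z}=\delta_f$?
\end{question}

\begin{question}[{\cite[Question 6.9]{MZ23}, \cite[Question 1.2]{MWY25}}]\label{q2}
Does bigness of $R_f$ force $f$ to be int-amplified?
\end{question}

\subsection{Structure theorems}
A \emph{fibration} is a surjective morphism $\pi\colon X\to Y$ of normal projective varieties with connected fibres. We write $R_f=\Rh+\Rv$ for the decomposition into horizontal and vertical parts over $Y$. We call $\pi$ an \emph{extremal Fano contraction} if $\dim Y<\dim X$, $\rho(X)=\rho(Y)+1$, and $-K_X$ is $\Q$-Cartier and $\pi$-ample.

Meng, Wang and Yang \cite[Theorems 1.3 and 1.5]{MWY25} study extremal Fano contractions with $X$ smooth and $\delta_f>\delta_{f|_Y}$ in two settings. In the first, $Y$ is abelian and $f$ has a Zariski dense orbit. In the second, $\pi$ is smooth, $\rho(Y)=1$ and $\delta_{f|_Y}=1$. They prove that $f^*R_f\equiv\delta_fR_f$, and that the $f$-Iitaka fibration of $R_f$ is a rational map whose base $Z$ is $\delta_f$-polarized with $0<\dim Z<\dim X$. Our first theorem removes their additional hypotheses and determines $X$ and $f$ up to a finite cover.

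\begin{theorem}\label{thm:fano}
Let $f$ be a surjective endomorphism of a normal projective variety $X$. Let $\pi\colon X\to Y$ be an $f$-equivariant extremal Fano contraction with $\dim Y>0$ and klt general fibre. Suppose that $\delta_f>\delta_{f|_Y}$.
\begin{enumerate}
\item The divisor $\Rh$ is $\Q$-Cartier and semiample, and $f^*\Rh\sim_\Q\delta_f\Rh$. We have $f^*R_f\equiv\delta_fR_f$ if and only if $\Rv=0$, and this holds when $f|_Y$ is quasi-\'etale.
\item The $f$-Iitaka fibration of $\Rh$ is a morphism $\varphi\colon X\to Z$, and $f|_Z$ is $\delta_f$-polarized. The morphism $(\pi,\varphi)\colon X\to Y\times Z$ is finite and surjective. In particular $\dim Z=\dim X-\dim Y$.
\item There is a finite group $G$ acting faithfully on normal projective varieties $\wh Y$ and $\wh Z$ such that
\[Y=\wh Y/G,\qquad Z=\wh Z/G,\qquad X=(\wh Y\times\wh Z)/G.\]
The cover $\wh Y\times\wh Z\to X$ is quasi-\'etale, and $f$ lifts to a product $\wh g\times\wh h$ of endomorphisms of $\wh Y$ and $\wh Z$.
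\end{enumerate}
\end{theorem}

\begin{remark}
In both settings of \cite{MWY25} the map $f|_Y$ is \'etale, so Theorem \ref{thm:fano} contains both of their structure theorems. Its hypotheses are sharp: the base $Z$ can be a point if ``klt'' is relaxed to ``log canonical'', or if $\delta_f=\delta_{f|_Y}$ (Examples \ref{ex:lc} and \ref{ex:equal}). Parts (2) and (3) also hold for a larger class of fibrations; see Theorem \ref{thm:split}.
\end{remark}

The second theorem needs no fibration and no restriction on the singularities. In general $R_f$ is not an eigenvector of $f^*$, as $(x,y)\mapsto(x^2,y^3)$ on $\PP^1\times\PP^1$ shows, so we consider its components separately. We say that an effective divisor has \emph{weight $q$} if, on the span of the classes of its iterated pullbacks, $f^*$ is diagonalizable over $\C$ with all eigenvalues of modulus $q$.

\begin{theorem}\label{thm:weights}
Let $f$ be a surjective endomorphism of a normal projective variety $X$. After replacing $f$ by an iterate, the following hold.
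\begin{enumerate}
\item Every irreducible component of $R_f$ has a weight, which is an integer at least $2$.
\item For each $q$, the base of the $f$-Iitaka fibration of the sum of the components of weight $q$ is $q$-polarized.
\item The base of the $f$-Iitaka fibration of $R_f$ is int-amplified.
\end{enumerate}
Moreover, if $R_{f^s}$ is big for some $s\ge1$, then $f$ is int-amplified.
\end{theorem}

Here a point counts as $q$-polarized for every $q$. Thus Question \ref{q2} has a positive answer for all normal projective varieties. Question \ref{q1} has a negative answer, even when $R_f$ has a component of weight $\delta_f$ (Example \ref{ex:q1}).

The third theorem describes the directions that the ramification divisor does not see. It assumes no inequality between dynamical degrees. For an equivariant fibration $X\to Y$ with geometric generic fibre $F$, we say that $f$ is \emph{$q$-polarized over $Y$} if $q>1$ and $(f^*D)|_F\equiv qD|_F$ for some $D\in\N^1(X)$ that is ample on $F$. For an extremal Fano contraction, this holds for some integer $q$ as soon as $f$ has degree greater than one on the fibres.

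\begin{theorem}\label{thm:toric}
Let $\pi\colon X\to Y$ be an $f$-equivariant fibration such that $f$ is $q$-polarized over $Y$ for an integer $q$, and such that $\pi_1^{\mathrm{et}}(F_{\mathrm{reg}})$ is finite. Let $X\dashrightarrow Z$ be the $f$-Iitaka fibration of $\Rh$, and let $r$ be the transcendence degree of $\C(X)$ over the compositum $\C(Y)\C(Z)$. Then $f|_Z$ is $q$-polarized.

Moreover, after replacing $(f,q)$ by $(f^s,q^s)$ for some $s$, the map $f$ lifts to an endomorphism $\wh f$ of a finite cover $\wh X$, and there is a transcendence basis $w_1,\dots,w_r$ of $\C(\wh X)$ over $\C(Y)\C(Z)$ such that
\[\wh f^*w_i=c_iw_i^q,\qquad c_i\text{ algebraic over }\C(Y)\C(Z).\]
\end{theorem}

The finiteness hypothesis holds when $F$ is a klt Fano variety \cite[Theorem 2]{Xu14}.

\subsection{Kawaguchi--Silverman conjecture}
Suppose that $f$ is defined over $\overline\Q$. The arithmetic degree of $x\in X(\overline\Q)$ is $\alpha_f(x)=\lim h(f^n(x))^{1/n}$, where $h\ge1$ is an ample height. The Kawaguchi--Silverman conjecture (KSC) \cite{KS16} predicts that $\alpha_f(x)=\delta_f$ when the orbit of $x$ is Zariski dense. Theorem \ref{thm:fano} extends the reduction behind \cite[Corollaries 1.8 and 1.9]{MWY25} to every base.

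\begin{corollary}\label{cor:ksc}
Let $\pi\colon X\to Y$ be an $f$-equivariant extremal Fano contraction with $\dim Y>0$ and klt general fibre. Let $Z$ be the base of the $f$-Iitaka fibration of $R_f$. Then
\[\delta_f=\max\{\delta_{f|_Y},\delta_{f|_Z}\}.\]
Over $\overline\Q$, KSC holds for $f$ if $\delta_f>\delta_{f|_Y}$, and also if it holds for $f|_Y$.
\end{corollary}

\subsection{New ingredients and comments}
In place of the cone decompositions of \cite{MWY25}, we use slopes of relative tangent sheaves. The main tool is an inequality between such slopes and volumes on the leaves (Proposition \ref{prop:volume}). It is a quantitative form of the jet argument of Bogomolov--McQuillan \cite{BM16}, Bost \cite{Bos01} and Campana--P\u aun \cite{CP19}, with vanishing orders counted as in Fujita's volume bound \cite{Fuj18}. The telescoping argument in Proposition \ref{prop:key} is modelled on \cite[Lemma 7.1]{MWY25}.

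The plan of proving that fibres are toric, and then finding rational functions from relations among boundary divisors, comes from \cite[Theorems 1.6 and 6.3]{MWY25}. We apply it to the fibres of $X\dashrightarrow Y\times Z$. The torus arises from Galois groups of iterates, an idea due to Moraga, Y\'a\~nez and Yeong \cite{MYY24}; see also \cite{JL26} for Galois endomorphisms of smooth varieties. Since we work with Weil divisors throughout, the singularities of equivariant covers, which are the obstacle named in \cite{MWY25}, cause no difficulty. The prototype of Theorem \ref{thm:fano}(3) is Amerik's theorem \cite{Ame03} on projective bundles with $f|_Y=\mathrm{id}$.

We do not know whether, in Theorem \ref{thm:weights}, each component of $R_f$ is an actual eigenvector of an iterate of $f^*$.

\subsection{Structure of the paper}
Sections \ref{sec:prelim} and \ref{sec:iitaka} contain preliminaries and the dynamical Iitaka fibration of a Weil divisor. Section \ref{sec:slopes} gives the slope estimates. Theorems \ref{thm:weights}, \ref{thm:toric} and \ref{thm:fano} are proved in Sections \ref{sec:weights}, \ref{sec:toric} and \ref{sec:split}. Section \ref{sec:examples} contains the proof of Corollary \ref{cor:ksc} and the examples.

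\section{Preliminaries}\label{sec:prelim}

Throughout, $f$ is a surjective, hence finite, endomorphism of a normal projective variety $X$, and $A$ is an ample Cartier divisor on $X$. For an equivariant fibration $\pi\colon X\to Y$ we put $g=f|_Y$ and fix an ample divisor $H_Y$ on $Y$. The letter $C$ denotes positive constants that do not depend on the number of iterations.

\subsection{Varieties and divisors}
Let $\W(X)$ be the group of Weil divisors modulo algebraic equivalence, tensored with $\R$. For a resolution $\wt X\to X$, it is the quotient of $\N^1(\wt X)$ by the exceptional classes, and it contains $\N^1(X)$. Let $\PE(X)\subset\W(X)$ be the closed cone generated by effective divisors. Big divisors lie in its interior. We write $\xi\preceq\eta$ if $\eta-\xi\in\PE(X)$.

If $A$ is very ample, a prime divisor of degree $a$ lies in a member of $|aA|$. Hence any norm on $\W(X)$ is comparable on $\PE(X)$ with the degree, and
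\[0\preceq\xi\preceq\eta\quad\Longrightarrow\quad\|\xi\|\le C\|\eta\|.\]
Classes can be pulled back along equidimensional surjections and pushed forward along generically finite morphisms. Both operations respect $\preceq$. Since $f_*f^*=\deg f$, the map $f^*$ is invertible, and its inverse also respects $\preceq$. We put
\[\xi_{(m)}\coloneqq(f^*)^m\xi\qquad(m\in\Z),\]
and use the same notation on any variety on which $f$ induces an endomorphism. If $\xi$ is nef or ample, so is $\xi_{(m)}$.

Let $e_f(P)$ be the ramification index of $f$ along a prime divisor $P$. We call $P$ \emph{totally periodic} if $f^{-s}(P)=P$ for some $s\ge1$.

\begin{lemma}\label{lem:finite}
Let $\Sigma$ be a finite set of prime divisors that contains all components of $f^{-1}(P)$ for every $P\in\Sigma$. Then $f$ permutes $\Sigma$, and the members of $\Sigma$ are totally periodic.
\end{lemma}

\begin{proof}
The set of these components is a subset of $\Sigma$ that maps onto $\Sigma$. So it equals $\Sigma$, and the map is bijective.
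\end{proof}

\subsection{Equivariant fibrations}
A subfield $\C\subset K\subset\C(X)$ is \emph{invariant} if it is algebraically closed in $\C(X)$ and $f^*K\subset K$. A prime divisor $P$ is \emph{horizontal} over $K$, or over any model of $K$, if $\ord_P$ is trivial on $K$. Otherwise it is \emph{vertical}. The divisors $P$ and $f(P)$ are of the same kind.

An \emph{equivariant model} of $X$ is a birational morphism $X'\to X$ from a normal projective variety to which $f$ lifts as an endomorphism. Its exceptional divisors are totally periodic by Lemma \ref{lem:finite}. The next lemma is Nakayama's Chow reduction (\cite[Theorem 4.19]{Nak10}, \cite[Section 7]{MZ22}).

\begin{lemma}\label{lem:chow}
Let $K$ be an invariant subfield.
\begin{enumerate}
\item Let $Y$ be the normalization of the closure in $\operatorname{Chow}(X)$ of the general fibres of the rational map defined by $K$. Let $X'$ be the normalization of the universal family in $X\times Y$. Then $X'$ is an equivariant model, and $X'\to Y$ is an equidimensional equivariant fibration. We call $Y$ the \emph{Chow model} of $K$.
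\item Let $X\dashrightarrow Y$ and $X\dashrightarrow Z$ be equivariant, and suppose that $K$ is the algebraic closure of $\C(Y)\C(Z)$ in $\C(X)$. Then there are an equivariant model $X'$ and equivariant morphisms $X'\xrightarrow{\psi}Y'\to Y\times Z$, where $\psi$ is an equidimensional fibration and $\C(Y')=K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g$ be the induced rational self-map of $Y$. For general $y$ we have $f_*[X_y]=e[X_{g(y)}]$ with $e$ fixed. This equality of cycles persists on the closed graph of $g$, which is therefore finite over $Y$. So $g$ is a morphism by Zariski's main theorem, and $f\times g$ induces the lift to $X'$.

(2) The map $f$ induces an endomorphism of the normalization in $K$ of the image of $X$ in $Y\times Z$. Let $Y'$ be the normalized graph of the birational map from this variety to the Chow model. Take for $X'$ the normalized main component of the pullback to $Y'$ of the universal family.
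\end{proof}

Let $\pi\colon X\to Y$ be an equidimensional equivariant fibration. A vertical prime divisor $P$ maps onto a prime divisor $\pi(P)$. Let $m_\pi(P)$ be its coefficient in $\pi^*\pi(P)$; this is $1$ for all but finitely many $P$. From $\pi f=g\pi$ we get
\begin{equation}\label{eq:mult}
e_f(P)\,m_\pi(f(P))=m_\pi(P)\,e_g(\pi(P)).
\end{equation}

\begin{lemma}[{cf.\ \cite[Section 7]{CMZ20}}]\label{lem:vertical}
Let $\pi$ be as above, and let $P$ be a vertical prime divisor.
\begin{enumerate}
\item If $Q\subset Y$ is a prime divisor with $g(Q)=\pi(P)$, then there is a prime divisor $P'$ with $f(P')=P$ and $\pi(P')=Q$.
\item If $P'\ne P$ is a prime divisor with $\pi(P')=\pi(P)$, then $f^n(P')\ne f^n(P)$ for all $n\ge1$.
\item If $P$ is a component of $R_f$, then $\pi(P)=g^j(Q)$ for some component $Q$ of $R_g$ and some $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $K=\C(Y)$. The extension $f^*\C(X)/g^*K$ is regular. So $\operatorname{Gal}(\overline K/g^*K)$ acts on $f^*\C(X)\cdot\overline K$ fixing $f^*\C(X)$. This group is transitive on the extensions to $\overline K$ of a valuation of $g^*K$. Hence the valuation of $f^*\C(X)$ given by $P$ and the valuation of $K$ given by $Q$ have, up to scaling, a common extension to $\C(X)$. Since $f$ is finite, this extension is given by a prime divisor $P'$.

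(2) The vertical prime divisors that share their image with another one form a finite set. By (1), Lemma \ref{lem:finite} applies to this set.

(3) If $f^{-s}(P)=P$, then \eqref{eq:mult} for $f^s$ shows that $g^s$ is ramified along $\pi(P)$. So $g$ is ramified along a member of the cycle of $\pi(P)$. If $P$ is not totally periodic, its iterated preimages have infinitely many components. Choose one, $P'\subset f^{-n}(P)$, with $m_\pi(P')=1$. By \eqref{eq:mult} for $f^{n+1}$, the map $g^{n+1}$ is ramified along $\pi(P')$. So $g$ is ramified along $g^i(\pi(P'))$ for some $i\le n$.
\end{proof}

The proofs of (1) and (2) also apply to finite surjective self-maps that are semilinear over an automorphism of the ground field. We use this in Section \ref{sec:toric}.

\subsection{Foliations and slopes}
For a fibration $X\to Y$, let $T_{X/Y}\subset T_X$ be the saturated subsheaf of vector fields that kill $\C(Y)$. Sheaves are considered only outside codimension two, and first Chern classes lie in $\W(X)$.

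\begin{lemma}\label{lem:hurwitz}
For an equivariant fibration $\pi\colon X\to Y$ we have
\[f^*c_1(T_{X/Y})-c_1(T_{X/Y})=\Rh.\]
\end{lemma}

\begin{proof}
We compute the determinant of $df\colon T_{X/Y}\to f^*T_{X/Y}$ at a general point of a prime divisor $P$. If $P$ is horizontal, then $\pi$ is smooth and $g$ is \'etale at the relevant points. So the determinant vanishes to order $e_f(P)-1$.

If $P$ is vertical, some $u\in\C(Y)$ has $\ord_Pu\neq0$, and a vector field killing $u$ is tangent to $P$. Thus $T_{X/Y}$ is a subbundle of $T_X(-\log P)$, and likewise along $f(P)$. In analytic coordinates $f$ is $(t,x)\mapsto(t^e,x)$, so $df$ is an isomorphism of logarithmic tangent bundles. Hence the determinant does not vanish.
\end{proof}

A \emph{movable class} is a linear form $\alpha$ on $\W(X)$ that is nonnegative on $\PE(X)$. Equivalently, it is a movable class on $\wt X$ that vanishes on the exceptional divisors. A product of $\dim X-1$ nef classes is movable. The slope of a torsion-free sheaf $\cE$ is $c_1(\cE)\cdot\alpha/\operatorname{rank}\cE$. Applying \cite{GKP16} and \cite[Section 2 and Theorem 1.1]{CP19} on $\wt X$ gives the following facts.

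\begin{enumerate}
\item[(S1)] Harder--Narasimhan filtrations exist, and $\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products.
\item[(S2)] A foliation $\cF\subset T_X$ with $\mu_{\min}(\cF)>0$ has algebraic leaves.
\end{enumerate}

Let $\cF$ be a term of the Harder--Narasimhan filtration of $T_{X/Y}$ with $\mu_{\min}(\cF)>0$. The linear map $\bigwedge^2\cF\to T_{X/Y}/\cF$ given by the Lie bracket vanishes by (S1). So $\cF$ is a foliation, and its leaves are algebraic. We also need the following.

\begin{enumerate}
\item[(S3)] If $\alpha\circ f^*=q\alpha$ with $q>0$, then $\mu_{\max}(f^*\cE)=q\,\mu_{\max}(\cE)$.
\end{enumerate}

To see this, choose a finite cover $p$ of $X$ such that $fp$ is Galois. The movable class $\alpha\circ p_*$ is a positive multiple of $\alpha\circ(fp)_*$, so it is Galois invariant. Hence the maximal destabilizing subsheaf of $(fp)^*\cE$ descends to a subsheaf of $\cE$, which gives (S3).

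\section{Dynamical Iitaka fibration}\label{sec:iitaka}

\begin{definition}
Let $E$ be an effective Weil divisor. Let $\OO_f(E)$ be the ring of rational functions whose polar divisors are supported in $\bigcup_{i\ge0}f^{-i}(E)$, and let $K_f(E)$ be its fraction field. The ring is integrally closed in $\C(X)$ and stable under $f^*$, so $K_f(E)$ is invariant. The \emph{$f$-Iitaka fibration} of $E$ is the rational map from $X$ to the Chow model of $K_f(E)$.
\end{definition}

The field $K_f(E)$ is finitely generated, so it is the function field of the base of the Iitaka fibration of $\sum_{i=0}^s(f^i)^*E$ for large $s$. Thus the definition agrees with that of \cite[Section 4]{MZ23} when $E$ is $\Q$-Cartier. Since $R_{f^s}=\sum_{i<s}(f^i)^*R_f$, the rings attached to $R_f$ and $\Rh$ do not change when $f$ is iterated.

\begin{lemma}\label{lem:iitaka}
Let $\sigma\colon X'\to X$ be an equivariant model. Let $\varphi\colon X'\to Z$ be a fibration with $\C(Z)=K_f(E)$, and let $H$ be ample on $Z$.
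\begin{enumerate}
\item We have $\sigma_*\varphi^*H\preceq C\sum_{i=0}^sE_{(i)}$ for some $s$.
\item Every component $P$ of $E$ is totally periodic or vertical over $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Generators of $K_f(E)$, together with $1$, span a linear system on $Z$ that defines a birational map. On a resolution of this system, its moving part is big, so a multiple of it dominates $H$. The corresponding moving part on $X$ is bounded by $C\sum_{i\le s}(f^i)^*E$.

(2) This is close to \cite[Lemma 4.2]{MZ23}. The group $\Cl(X)$ is an extension of a finitely generated group by the abelian variety $\Pic^0(\wt X)$. Hence $f^*$ satisfies a nonzero integer polynomial on $\Cl(X)$, and there is a nontrivial relation $\sum a_i(f^i)^*P=\dv(u)$. Suppose that $P$ is not totally periodic. By Lemma \ref{lem:finite}, the divisors $(f^i)^*P$ then have infinitely many components in total, so they satisfy no linear recurrence. Thus $\dv(u)\ne0$. Since $u\in K_f(E)$, some component of some $f^{-i}(P)$ is vertical. So $P$ is vertical.
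\end{proof}

A class $\xi\in\PE(X)$ has weight $q$ exactly when the classes $q^{-m}\xi_{(m)}$, $m\in\Z$, are bounded. If $\xi$ has weight $q$, then so do all $\xi_{(m)}$ and all $\eta$ with $0\preceq\eta\preceq C\xi$. Weights are preserved by equivariant pullback and pushforward. Weight $q$ for $f$ is the same as weight $q^s$ for $f^s$.

\begin{lemma}\label{lem:base}
Let $X\dashrightarrow Z$ be the $f$-Iitaka fibration of $E$.
\begin{enumerate}
\item If $E$ has an integer weight $q\ge2$, then $f|_Z$ is $q$-polarized.
\item Suppose that every component of $E$ has a weight greater than $1$. Then $f|_Z$ is int-amplified. If $E$ is big, then $f$ is int-amplified.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the notation of Lemma \ref{lem:iitaka}, and put $h=f|_Z$. Since $\sigma^*A$ is nef and big, $\varphi^*M\cdot(\sigma^*A)^{\dim X-1}>0$ for every nonzero nef class $M$ on $Z$. So $\|M\|\le C\|\sigma_*\varphi^*M\|$ on the nef cone, and Lemma \ref{lem:iitaka}(1) gives
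\[\|H_{(m)}\|\le C\sum_{i=0}^s\|E_{(m+i)}\|\qquad(m\in\Z).\]

In case (1), the group generated by $q^{-1}h^*$ on $\N^1(Z)$ is therefore bounded. Its closure is compact and preserves the ample cone. Averaging $H$ over it gives an ample eigenvector with eigenvalue $q$. Then $h$ is $q$-polarized by \cite[Proposition 1.1]{MZ18}.

In case (2), we have $H_{(-m)}\to0$ as $m\to\infty$. So all eigenvalues of $h^*$ on $\N^1(Z)$ have modulus greater than $1$. This is equivalent to $h$ being int-amplified \cite[Theorem 1.1]{Men20}. If $E$ is big, then $A\preceq CE$, and the same argument applies to $A$.
\end{proof}

\section{Slopes of relative tangent sheaves}\label{sec:slopes}

\begin{proposition}\label{prop:volume}
Let $\alpha$ be a movable class, and let $\cF$ be a foliation of rank $d$ with $\mu\coloneqq\mu_{\min}(\cF)>0$. Let $\Lambda$ be the closure of a general leaf. Then every nef class $L\in\N^1(X)$ satisfies
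\[L\cdot\alpha\ \ge\ \frac{d}{d+1}\,\mu\,(L^d\cdot\Lambda)^{1/d}.\]
\end{proposition}

\begin{proof}
By continuity and homogeneity we may assume that $L$ is an ample Cartier divisor. Put $v=L^d\cdot\Lambda$. Let $U\subset X_{\mathrm{reg}}$ be the open set where $\cF$ is a subbundle of $T_X$. Its complement has codimension at least two. On $U$, the bundle of $k$-jets of $\OO(mL)$ along the leaves has a filtration with graded pieces $\Sym^j\cF^\vee\otimes\OO(mL)$, $0\le j\le k$.

Let $\cE_m$ be the image of $H^0(X,mL)\otimes\OO_U$ in this bundle, with $k$ large in terms of $m$. Its rank $r_m$ is the dimension of the image of $H^0(X,mL)\to H^0(\Lambda,mL)$, so
\[r_m=(1+o(1))\,vm^d/d!.\]
Let $r_{m,j}$ be the rank of the $j$-th graded piece of $\cE_m$. By (S1), this piece has slope at most $mL\cdot\alpha-j\mu$. Since $\cE_m$ is globally generated,
\[0\le c_1(\cE_m)\cdot\alpha\le m r_m\,L\cdot\alpha-\mu\sum_jj\,r_{m,j}.\]
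We have $r_{m,j}\le\binom{j+d-1}{d-1}$ and $\sum_j r_{m,j}=r_m$. Under these constraints, the last sum is smallest when the $r_{m,j}$ are maximal up to $j=(1+o(1))v^{1/d}m$. Hence
\[\sum_jj\,r_{m,j}\ge(1+o(1))\,\frac d{d+1}\,v^{1/d}\,mr_m.\]
Divide by $mr_m$ and let $m\to\infty$.
\end{proof}

For the rest of this section, $\pi\colon X\to Y$ is an equivariant fibration whose geometric generic fibre $F$ has dimension $d>0$. Let $\N_F$ be the image of $\N^1(X)$ in $\N^1(F)$. The map $f^*$ acts invertibly on $\N_F$. Both it and its inverse preserve nefness, ampleness and bigness on $F$.

\begin{lemma}\label{lem:relpol}
Let $L$ be a nef class on $X$ that is big on $F$, and let $q>1$ be real. Then $f$ is $q$-polarized over $Y$ if and only if the classes $q^{-m}L_{(m)}$, $m\in\Z$, are bounded in $\N_F$. In this case the following hold.
\begin{enumerate}
\item The lift of $f$ to an equivariant model is $q$-polarized over $Y$. So is $f|_{Y'}$, for equivariant fibrations $X\to Y'\to Y$.
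\item The number $q^d$ is the degree of $f$ on a general fibre, so it is an integer.
\item If $P$ is a horizontal prime divisor with $f^{-s}(P)=P$, then $(f^s)^*P=q^sP$.
\item There is $\epsilon>0$ such that $q^{-m}L_{(m)}-\epsilon A$ is big on $F$ for all $m\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $F$, every nef class is dominated by a multiple of $L$. So the boundedness condition says that $q^{-1}f^*$ generates a bounded group on $\N_F$. An ample eigenvector $D$ with eigenvalue $q$ implies this, and conversely one is obtained by averaging as in Lemma \ref{lem:base}.

For (1), apply the criterion to the pullback of $L$, and note that the space attached to $Y'\to Y$ embeds equivariantly in $\N_F$. Parts (2) and (3) follow from the projection formula for $D^d\cdot F$ and $P\cdot D^{d-1}\cdot F$. For (4), choose $c,\epsilon>0$ such that $L-cD$ is big and $cD-\epsilon A$ is ample on $F$. Then $q^{-m}L_{(m)}-cD$ is big on $F$ for all $m$.
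\end{proof}

\begin{proposition}\label{prop:bound}
Let $f$ be $q$-polarized over $Y$, and let $L$ be a nef class that is big on $F$. Then
\[c_1(T_{X/Y})\preceq Cq^{-m}L_{(m)}\qquad\text{for all }m\in\Z.\]
\end{proposition}

\begin{proof}
Put $M=q^{-m}L_{(m)}$, and take $\epsilon$ from Lemma \ref{lem:relpol}(4). By duality, it suffices to prove that $c_1(T_{X/Y})\cdot\alpha\le(2d/\epsilon)M\cdot\alpha$ for every movable class $\alpha$. We may assume that the left side is positive.

The maximal destabilizing subsheaf $\cF\subset T_{X/Y}$ has slope $\mu\ge c_1(T_{X/Y})\cdot\alpha/d>0$, so it is a foliation with algebraic leaves. Let $d'$ be its rank and $\Lambda$ the closure of a general leaf. For large $t$, the class $M-\epsilon A+t\pi^*H_Y$ is represented by an effective divisor. This divisor does not contain $\Lambda$, and $\pi(\Lambda)$ is a point. Since $M$ and $A$ are nef, it follows that
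\[M^{d'}\cdot\Lambda\ge\epsilon^{d'}A^{d'}\cdot\Lambda\ge\epsilon^{d'}.\]
Proposition \ref{prop:volume} now gives $M\cdot\alpha\ge\epsilon\mu/2$.
\end{proof}

\begin{proposition}\label{prop:primitive}
Suppose that no invariant field lies strictly between $\C(Y)$ and $\C(X)$. Suppose also that some component $P$ of $\Rh$ is not totally periodic. Then $f$ is $q$-polarized over $Y$ for some real $q>1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:iitaka}(2), the field $K_f(P)$ is not contained in $\C(Y)$. So $\C(X)$ is algebraic over $\C(Y)K_f(P)$, and $\sum_{i\le s}P_{(i)}+\pi^*H_Y$ is big for large $s$.

Consider the movable classes that vanish on $\pi^*H_Y$. They form a closed convex cone that contains no line, is stable under $\alpha\mapsto\alpha\circ f^*$, and contains $A^{d-1}\cdot F$. The degree $e$ of $f$ on a general fibre is at least $2$, because $\Rh\ne0$. The Khovanskii--Teissier inequality gives
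\[A_{(m)}\cdot A^{d-1}\cdot F\ge e^{m/d}A^d\cdot F.\]
By the Perron--Frobenius theorem for cones, our cone contains some $\alpha\ne0$ with $\alpha\circ f^*=q\alpha$ and $q\ge e^{1/d}>1$.

A big class is positive on $\alpha$, so $P\cdot\alpha>0$. Lemma \ref{lem:hurwitz} then gives $c_1(T_{X/Y})\cdot\alpha>0$. Let $\cF\neq0$ be the largest term of the Harder--Narasimhan filtration of $T_{X/Y}$ with $\mu_{\min}(\cF)>0$. By (S3) we have $\mu_{\max}(f^*(T_{X/Y}/\cF))\le0$, so $df$ maps $\cF$ into $f^*\cF$. The leaves of $\cF$ are algebraic, so the functions killed by $\cF$ form an invariant field of transcendence degree $\dim X-\operatorname{rank}\cF$. This field contains $\C(Y)$. By assumption it equals $\C(Y)$, and hence $\cF=T_{X/Y}$.

Apply Proposition \ref{prop:volume} to $L=A+q^{-m}A_{(m)}$. Since $L\cdot\alpha=2A\cdot\alpha$, the numbers $L^d\cdot F$ are bounded for $m\in\Z$. So are the numbers $q^{-m}A_{(m)}\cdot A^{d-1}\cdot F$. We conclude by Lemma \ref{lem:relpol}.
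\end{proof}

\section{Proof of Theorem \ref{thm:weights}}\label{sec:weights}

\begin{proposition}\label{prop:key}
Let $X\to Y$ be an equivariant fibration such that $f$ is $q$-polarized over $Y$. Then every component $P$ of $\Rh$ has weight $q$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:relpol}(2) and (3), we may assume that $q$ is an integer and that $P$ is not totally periodic. We may also replace $X$ by any equivariant model and $P$ by its strict transform.

\step{Step 1. Choice of a model.}
The field $K_f(P)$ can only shrink on passing to a higher equivariant model. Choose a model on which its transcendence degree is minimal. It is then the same on all higher models. Let $Z$ be its Chow model, put $h=f|_Z$, and let $H$ be an ample Cartier divisor on $Z$. By Lemma \ref{lem:chow}(2), we may assume that there are equivariant morphisms
\[X\xrightarrow{\psi}Y'\to Y\times Z,\]
where $\psi$ is an equidimensional fibration and the second map is generically finite onto its image. Let $\varphi\colon X\to Z$ be the composite. By Lemma \ref{lem:iitaka}, the divisor $P$ is vertical over $Z$, hence over $Y'$, and
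\begin{equation}\label{eq:compare}
P\preceq C\varphi^*H,\qquad\varphi^*H\preceq C\sum_{i=0}^sP_{(i)}.
\end{equation}
In particular $\dim Y'>\dim Y$.

\step{Step 2. Forward growth.}
Put $c=c_1(T_{X/Y})$. Proposition \ref{prop:bound} with $L=A$ and $m=-n$ gives $c_{(n)}\preceq Cq^nA$. Lemma \ref{lem:hurwitz} gives $P_{(n)}\preceq c_{(n+1)}-c$ for $n\ge0$. Thus $\|P_{(n)}\|\le Cq^n$, and by \eqref{eq:compare} also $\|H_{(n)}\|\le Cq^n$, for $n\ge0$.

The positive powers of $q^{-1}h^*$ on $\N^1(Z)$ are therefore bounded. Their Ces\`aro means converge to the projection onto $\ker(h^*-q)$ along $\operatorname{im}(h^*-q)$, which is defined over $\Q$. So
\[D_Z\coloneqq\lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}q^{-n}H_{(n)}\]
is a rational nef class with $h^*D_Z=qD_Z$. If $D_Z$ is big, then $P\preceq C\varphi^*D_Z$, and $P$ has weight $q$.

\step{Step 3. The class $D_Z$ is big.}
Suppose that its numerical dimension $\nu$ is less than $z=\dim Z$, and put $\gamma=D_Z^\nu\cdot H^{z-\nu-1}$. For $n\ge0$, the numbers $H_{(n)}\cdot\gamma$ are positive rationals with bounded denominators. Also $D_Z\cdot\gamma=0$. Hence
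\begin{equation}\label{eq:gamma}
\inf_{n\ge0}H_{(n)}\cdot\gamma>0,\qquad\liminf_{n\to\infty}q^{-n}H_{(n)}\cdot\gamma=0.
\end{equation}
The class $\alpha=\varphi^*\gamma\cdot A^{\dim X-z}$ is movable. On $\N^1(Z)$, the form $\alpha\circ\varphi^*$ is a positive multiple of $\gamma$.

Put $\xi=c_1(T_{X/Y})-c_1(T_{X/Y'})$. The map $d\psi$ embeds $T_{X/Y}/T_{X/Y'}$ in $\psi^*T_{Y'/Y}$ as a subsheaf of full rank. The pullback of $H$ to $Y'$ is nef, and it is big on the generic fibre over $Y$. So Proposition \ref{prop:bound} for $Y'\to Y$ gives
\[\xi\preceq\psi^*c_1(T_{Y'/Y})\preceq Cq^{-m}\varphi^*H_{(m)}\qquad(m\in\Z).\]
Pull this back by $f^n$, evaluate on $\alpha$, and take the lower limit as $m\to\infty$. By \eqref{eq:gamma}, we get $\xi_{(n)}\cdot\alpha\le0$ for every $n$.

By Lemma \ref{lem:hurwitz}, the class $f^*\xi-\xi$ is the part of $R_f$ that is horizontal over $Y$ and vertical over $Y'$. This part contains $P$. Therefore
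\[\sum_{i=0}^{n-1}P_{(i)}\cdot\alpha\le(\xi_{(n)}-\xi)\cdot\alpha\le-\xi\cdot\alpha\qquad\text{for all }n\ge1.\]
By \eqref{eq:compare}, the series $\sum_nH_{(n)}\cdot\gamma$ converges. This contradicts \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
We prove by induction on $\dim X$ that every component $P$ of $R_f$ has a weight $q>1$, some power of which is an integer. There is nothing to prove for a point. Choose a maximal invariant subfield of $\C(X)$ other than $\C(X)$. After passing to an equivariant model, it is given by an equidimensional equivariant fibration $\pi\colon X\to Y$. There are three cases.

If $P$ is totally periodic, then $(f^s)^*P=aP$ for some $s$ and some integer $a\ge e_f(P)\ge2$. So $P$ has weight $a^{1/s}$.

If $P$ is horizontal and not totally periodic, apply Propositions \ref{prop:primitive} and \ref{prop:key} and Lemma \ref{lem:relpol}(2).

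If $P$ is vertical, then $\pi(P)=g^j(Q)$ for a component $Q$ of $R_g$, by Lemma \ref{lem:vertical}(3). So the class of $\pi(P)$ is a positive multiple of $Q_{(-j)}$. By induction it has a weight of the required kind, and $P\preceq\pi^*\pi(P)$ has the same weight.

Every component of $R_{f^s}$ is dominated by some $P_{(i)}$. So (1) holds for a suitable iterate. The other assertions follow from Lemma \ref{lem:base}.
\end{proof}

\section{Proof of Theorem \ref{thm:toric}}\label{sec:toric}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
The map $f|_Z$ is $q$-polarized by Proposition \ref{prop:key} and Lemma \ref{lem:base}. For the rest we may assume that $r>0$.

Let $\K$ be an algebraic closure of $\C(X)$, and extend $f^*$ to an automorphism $\tau$ of $\K$. If a finite extension of $\C(X)$ in $\K$ is mapped into itself by $\tau$, then $f$ lifts to the normalization of $X$ in it. So the assertion concerns only fields, and we may replace $X$ by an equivariant model while keeping $Z$. This replaces $\pi_1^{\mathrm{et}}(F_{\mathrm{reg}})$ by a quotient. Thus we may assume that we have morphisms $X\xrightarrow{\psi}Y'\to Y\times Z$ as in Lemma \ref{lem:chow}(2). A component of $R_f$ that is horizontal over $Y'$ is then totally periodic, either because it is exceptional or by Lemma \ref{lem:iitaka}(2).

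\step{Step 1. The universal quasi-\'etale cover of the fibre.}
Let $k\subset\K$ be the algebraic closure of $\C(Y)$, so that $F$ is a variety over $k$. Let $M\subset\K$ be the maximal extension of $k(F)$ that is unramified along all prime divisors of $F$. It is finite, by the hypothesis and the purity of the branch locus. Let $V$ be the normalization of $F$ in $M$. It has no nontrivial quasi-\'etale cover.

The pullback of a quasi-\'etale cover by a finite map is quasi-\'etale, so $\tau M\subset M$. Hence $\tau$ induces a finite surjective map $\phi\colon V\to V$, semilinear over $k$. By Lemma \ref{lem:relpol}(1), and because $q$ is an integer, there is an ample Cartier divisor $D$ on $V$ with $\phi^*D\equiv qD$. Let $\beta\colon V\to B$ be the Stein factorization of $V\to Y'\times_Y\operatorname{Spec}k$. It is equidimensional of relative dimension $r$, and $\phi$ descends to $B$. Until the end of Step 3, ``horizontal'' and ``vertical'' refer to $\beta$.

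The ramification indices of $\phi$ are those of $f$. So the horizontal components of $R_\phi$ are totally periodic. After iteration, Lemma \ref{lem:relpol}(3) gives a reduced horizontal divisor $\Delta=\sum\Delta_j$ such that $\phi^*\Delta_j=q\Delta_j$ for all $j$, and such that $\phi$ is unramified along every other horizontal prime divisor.

\step{Step 2. The iterates are Galois along the fibres of $\beta$.}
Put $M_n=\tau^n(M)\cdot k(B)\subset M$, and factor $\phi^n$ accordingly into finite maps of normal varieties
\[V\xrightarrow{p_n}V_n\to V,\qquad k(V_n)=M_n.\]
The degree of $p_n$ is the degree of $\phi^n$ on the fibres of $\beta$, which is $q^{nr}$.

We claim that the ramification index of $p_n$ along a prime divisor $P$ depends only on $p_n(P)$. The map $V_n\to V$ comes from a base change, so it is unramified along horizontal divisors. Hence, for horizontal $P$, the index is $q^n$ if $\phi^n(P)\subset\Delta$, and $1$ otherwise. If $P$ is vertical and $p_n(P')=p_n(P)$, then $\beta(P')=\beta(P)$ and $\phi^n(P')=\phi^n(P)$. So $P'=P$ by Lemma \ref{lem:vertical}(2). This proves the claim.

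By Abhyankar's lemma, the Galois closure of $p_n$ is quasi-\'etale over $V$. Therefore $p_n$ is Galois. Its groups $G_n=\operatorname{Gal}(M/M_n)$ form an increasing sequence of subgroups of $\operatorname{Aut}(V/B)$. We have $|G_n|=q^{nr}$, and $\phi^n$ is invariant under $G_n$.

\step{Step 3. The fibres of $\beta$ are toric.}
The group $G_n$ preserves the class $D\equiv q^{-n}(\phi^n)^*D$. Since $V$ has no nontrivial \'etale cover, its Picard group has no torsion, and so numerically trivial line bundles on $V$ are trivial. Hence $\bigcup_nG_n$ acts linearly on a projective embedding of $V$. By the Jordan--Schur theorem, this torsion group has an abelian subgroup of finite index. The identity component $T$ of its Zariski closure is thus a connected commutative linear group with dense torsion, that is, a torus. Moreover $|G_n\cap T|\ge q^{nr}/C$.

The torus $T$ acts faithfully, hence generically freely. Let $O$ be the closure of a general orbit. It lies in a fibre of $\beta$, so $t\coloneqq\dim T\le r$. The projection formula gives
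\[q^{nt}D^t\cdot O=((\phi^n)^*D)^t\cdot O\ge\deg(\phi^n|_O)\ge|G_n\cap T|\ge q^{nr}/C.\]
Hence $t=r$, and a general fibre $V_b$ is a normal projective toric variety under $T$.

The divisor $\Delta=\phi^{-n}(\Delta)$ is stable under every $G_n$, hence under $T$. So $\Delta|_{V_b}$ lies in the toric boundary. The classes $K_V+\Delta$ and $\phi^*(K_V+\Delta)$ differ by a vertical divisor, while $\phi^*$ multiplies $D$-degrees of divisors on the general fibre by $q$. Therefore $(K_{V_b}+\Delta|_{V_b})\cdot D^{r-1}=0$. Since the toric boundary is anticanonical, it equals $\Delta|_{V_b}$.

Choose $T$-eigenfunctions $u_1,\dots,u_r\in M^*$ with linearly independent characters. They are algebraically independent over $k(B)$. The horizontal part of $\dv(u_i)$ is supported on $\Delta$, so $\tau(u_i)/u_i^q$ has no horizontal zero or pole. Hence $\tau(u_i)/u_i^q$ lies in $k(B)$, which is algebraic over $K'\coloneqq\C(Y')$.

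\step{Step 4. Descent to a finite cover.}
Let $\omega_1,\dots,\omega_r$ be a basis of $\Omega^1_{\C(X)/K'}$. It is also a basis of $\Omega^1_{\K/K'}$ over $\K$. Write $du_i/u_i=\sum_ja_{ij}\omega_j$ with $a_{ij}\in\K$. By Step 3,
\[\sum_j\tau(a_{ij})\,f^*\omega_j=q\sum_ja_{ij}\omega_j.\]
The forms $f^*\omega_j$ are another basis of $\Omega^1_{\C(X)/K'}$. So $\tau$ maps the finite extension $\wh K=\C(X)(a_{ij})$ into itself. Let $\wh X$ be the corresponding cover.

Let $w_i\in\wh K$ be the product of the $n_i$ conjugates of $u_i$ over $\wh K$. These conjugates all have the same logarithmic differential, so $dw_i/w_i=n_i\,du_i/u_i$. Hence $w_i/u_i^{n_i}$ is algebraic over $K'$, and the $w_i$ have the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:fano}}\label{sec:split}

We need three lemmas. The first extends \cite[Proposition 8.4]{MZ22} to bases that are not $\Q$-factorial.

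\begin{lemma}\label{lem:nu}
Let $\pi\colon X\to Y$ be an equivariant fibration of relative dimension $d\ge0$. Let $L$ be a $\pi$-ample divisor with $f^*L\equiv qL$ and $q>\delta_g$. Then $L$ is nef, and its numerical dimension is at most $d$.
\end{lemma}

\begin{proof}
For large $t$ the divisor $L+t\pi^*H_Y$ is ample, and $q^{-n}(L+t\pi^*H_Y)_{(n)}\to L$. So $L$ is nef. If its numerical dimension exceeded $d$, the dynamical degree $\lambda_{d+1}(f)$ would be at least $q^{d+1}$. But the relative dynamical degrees of $f$ are $1,q,\dots,q^d$, and $\lambda_j(g)\le\delta_g^j$. So the product formula \cite[Theorem 1.1]{DN11} gives
\[\lambda_{d+1}(f)=\max_{i\le d}q^i\lambda_{d+1-i}(g)<q^{d+1}.\qedhere\]
\end{proof}

In the next two lemmas, $Y$ and $Z$ are normal projective varieties, $g$ is a surjective endomorphism of $Y$, and $h$ is a $q$-polarized endomorphism of $Z$.

\begin{lemma}\label{lem:product}
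Let $p\colon S\to Y\times Z$ be a finite surjective morphism with $S$ normal, and let $f_S$ be an endomorphism of $S$ lifting $g\times h$. Extend $f_S^*$ to an automorphism $\tau$ of $\overline{\C(S)}$. Then there are finite covers $\wh Y\to Y$ and $\wh Z\to Z$ such that $\C(S)\subset\C(\wh Y\times\wh Z)$, and such that $\tau$ induces endomorphisms $\wh g$ of $\wh Y$ and $\wh h$ of $\wh Z$.

If $S\to Y$ and $S\to Z$ have connected fibres, we can take $S=(\wh Y\times\wh Z)/G$, where $G$ acts diagonally and is the Galois group of both $\wh Y\to Y$ and $\wh Z\to Z$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of components of $R_p$ that dominate both $Y$ and $Z$. The map $g\times h$ is unramified along every divisor that dominates both factors. So
\[e_p(P)=e_{f_S}(P)\,e_p(f_S(P))\]
for every prime divisor $P\subset S$ that dominates both factors. Thus Lemma \ref{lem:finite} applies to $\Sigma$, and the same formula shows that each $P\in\Sigma$ satisfies $(f_S^n)^*P=P$ for some $n\geq1$. This contradicts Lemma \ref{lem:relpol}(3) for the Stein factorization of $S\to Y$. So $\Sigma$ is empty.

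By purity, $p$ is \'etale over a product $Y^\circ\times Z^\circ$ of smooth dense open sets. Its fundamental group is $\pi_1(Y^\circ)\times\pi_1(Z^\circ)$. Hence $\C(S)\subset k_Yk_Z$, where $k_Y$ and $k_Z$ are the algebraic closures of $\C(Y)$ and $\C(Z)$.

The Galois group of $k_Yk_Z$ over $\C(Y\times Z)$ is the product $\Gamma_Y\times\Gamma_Z$ of the two absolute Galois groups. Let $\Gamma$ be the open subgroup fixing $\C(S)$, and put $N_Y=\Gamma\cap\Gamma_Y$ and $N_Z=\Gamma\cap\Gamma_Z$. Their fixed fields in $k_Y$ and $k_Z$ are
\[k_Y\cap\C(S)k_Z\qquad\text{and}\qquad k_Z\cap\C(S)k_Y.\]
Both are mapped into themselves by $\tau$. Let $\wh Y$ and $\wh Z$ be the normalizations of $Y$ and $Z$ in them. Since $N_Y\times N_Z\subset\Gamma$, the first assertion follows.

If the fibres are connected, $\Gamma$ surjects onto both factors. Goursat's lemma then gives
\[G\coloneqq\Gamma/(N_Y\times N_Z)\cong\Gamma_Y/N_Y\cong\Gamma_Z/N_Z.\qedhere\]
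\end{proof}

\begin{lemma}\label{lem:eigen}
Suppose that $\delta_g<q$. Then every Weil $\Q$-divisor $\Theta$ on $Y\times Z$ with $(g\times h)^*\Theta\sim_\Q q\Theta$ is $\Q$-linearly equivalent to the pullback of a Weil $\Q$-divisor on $Z$.
\end{lemma}

\begin{proof}
Let $\wt Y$ and $\wt Z$ be resolutions. Let $\omega\neq0$ be a holomorphic $1$-form on $\wt Y$ with $g^*\omega=\lambda\omega$, and let $\kappa$ be a K\"ahler form with $i\omega\wedge\overline\omega\le\kappa$. Pulling back by $g^n$ and integrating against $\kappa^{\dim Y-1}$ shows that $|\lambda|^2\le\delta_g$. So the eigenvalues on $H^1(\wt Y,\C)$ have modulus less than $\sqrt q$. In the same way, those on $H^1(\wt Z,\C)$ have modulus at most $\sqrt q$.

The quotient of $\Cl(Y\times Z)$ by $\Cl(Y)\oplus\Cl(Z)$ is $\operatorname{Hom}(\operatorname{Alb}\wt Z,\Pic^0\wt Y)$. It embeds equivariantly in $H^1(\wt Y,\C)\otimes H^1(\wt Z,\C)$, where $q$ is not an eigenvalue. So $\Theta\sim_\Q\Theta_Y+\Theta_Z$ for divisors coming from the two factors, and $g^*\Theta_Y\sim_\Q q\Theta_Y$.

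The spectral radius of $g^*$ on $\W(Y)$ is $\delta_g$, because every effective class is dominated by an ample one. Hence a multiple of $\Theta_Y$ lies in $\Pic^0(\wt Y)$. There $g^*-q$ is an isogeny, so $\Theta_Y\sim_\Q0$.
\end{proof}

\begin{theorem}\label{thm:split}
Let $\pi\colon X\to Y$ be an equivariant fibration with $0<\dim Y<\dim X$ such that $\pi_1^{\mathrm{et}}(F_{\mathrm{reg}})$ is finite. Suppose that $f^*D\equiv qD$ for a $\pi$-ample Cartier divisor $D$ and some $q>\delta_g$. Then $q=\delta_f$, and the conclusions (2) and (3) of Theorem \ref{thm:fano} hold.
\end{theorem}

\begin{proof}
The number $q$ is a rational algebraic integer, hence an integer. It equals $\delta_f$ because $D+t\pi^*H_Y$ is ample for large $t$. Put $d=\dim X-\dim Y$. Let $Z$ and $r$ be as in Theorem \ref{thm:toric}, put $h=f|_Z$, and choose an ample divisor $H$ with $h^*H\sim qH$.

\step{Step 1. The map $X\dashrightarrow Y\times Z$ is dominant.}
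The normalization of its image has relative dimension $d-r$ over $Y$. The pullback of $H$ to it is ample over $Y$ and has numerical dimension $\dim Z$. So $\dim Z\le d-r$ by Lemma \ref{lem:nu}, and the image is all of $Y\times Z$.

\step{Step 2. We have $r=0$.}
Suppose that $r>0$. In this step we may iterate $f$. Theorem \ref{thm:toric} gives a finite cover $\wh X$ and a function $w$, transcendental over $\C(Y\times Z)$, with $\wh f^*w=cw^q$ and $c$ algebraic over $\C(Y\times Z)$. Extend $\wh f^*$ to an automorphism $\tau$ of $\overline{\C(X)}$. Apply Lemma \ref{lem:product} to the algebraic closure of $\C(Y\times Z)$ in $\C(\wh X)$. After enlarging $\wh X$, we may assume that this algebraic closure is $\C(\wh Y\times\wh Z)$, with $\wh f$ inducing $\wh g\times\wh h$.

We first arrange that $c\in\C(\wh Z)$. By Lemma \ref{lem:chow}(2), an equivariant model of $\wh X$ has an equidimensional equivariant fibration $\psi$ onto an equivariant model $S$ of $\wh Y\times\wh Z$. Let $f_S$ be the endomorphism of $S$, and define a $\Q$-divisor on $S$ by
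\[\Theta=\sum_Q\Bigl(\min_{\psi(P)=Q}\frac{\ord_Pw}{m_\psi(P)}\Bigr)Q,\]
where $P$ and $Q$ denote prime divisors. By Lemma \ref{lem:vertical}(1), the prime divisors over $Q$ map onto those over $f_S(Q)$. Together with \eqref{eq:mult}, this shows that the same construction applied to $\wh f^*w$ gives $f_S^*\Theta$. Therefore
\[f_S^*\Theta=q\Theta+\dv(c).\]
Push this equality forward to $\wh Y\times\wh Z$, keeping the name $\Theta$. By Lemma \ref{lem:eigen}, we have $N\Theta=\dv(a)+\Theta_Z$ for an integer $N>0$, a rational function $a$, and a divisor $\Theta_Z$ pulled back from $\wh Z$. Replace $w$ by $w^N/a$. The new factor $c$ has divisor $(\wh g\times\wh h)^*\Theta_Z-q\Theta_Z$, so $c\in\C(\wh Z)$.

Now let $E$ be the part of the polar divisor of $w$ on $\wh X$ that is horizontal over $Z$. Since $c\in\C(\wh Z)$, we have $\wh f^*E=qE$. By Lemma \ref{lem:finite}, each component $P$ of $E$ satisfies $(\wh f^s)^*P=q^sP$ for some $s\geq1$. A divisor that is vertical over $Y$ is dominated by a multiple of the pullback of $H_Y$. Since $q>\delta_g$, the divisor $P$ must be horizontal over $Y$. Moreover $f^s$ has ramification index $q^s$ along the image of $P$ in $X$. So this image lies in $\Xi\coloneqq\bigcup_{i\geq0}f^{-i}(\Rh)$.

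Thus a pole $P$ of $w$ that does not lie over $\Xi$ is vertical over $Z$. For such $P$, the valuation $\ord_P$ is nonnegative on $\OO_f(\Rh)$ and nontrivial on its fraction field $\C(Z)$. So some nonzero element of $\OO_f(\Rh)$ vanishes along $P$. Taking a product of powers of such elements, we find $0\ne b\in\OO_f(\Rh)$ such that all poles of $bw$ lie over $\Xi$. The characteristic polynomial of $bw$ over $\C(X)$ then has coefficients in $\OO_f(\Rh)$. Hence $w$ is algebraic over $\C(Z)$, a contradiction.

\step{Step 3. The graph is finite over $Y\times Z$.}
We now know that $\dim Z=d$. Let $X'$ be the normalized universal family over the Chow model $Z$, with projections $\sigma\colon X'\to X$ and $\varphi\colon X'\to Z$. Then $(\sigma,\varphi)$ is finite and $\varphi$ is equidimensional. The divisor $\sigma^*D+\varphi^*H$ is ample over $Y$. By Lemma \ref{lem:nu}, the divisor $D$ is nef and
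\[\sigma^*D\cdot(\varphi^*H)^d\cdot A'^{\,\dim Y-1}=0\]
for an ample divisor $A'$ on $X'$.

For any $z\in Z$, a multiple of $(\varphi^*H)^d$ is represented by an effective cycle that contains every component of $\varphi^{-1}(z)$. So $\sigma^*D$ is numerically trivial on all fibres of $\varphi$. Since $D$ is $\pi$-ample, a curve contracted by $(\pi\sigma,\varphi)$ would also be contracted by $(\sigma,\varphi)$. Hence $X'\to Y\times Z$ is finite.

By Lemma \ref{lem:product}, we have $X'=(\wh Y\times\wh Z)/G$, and $f$ lifts to $\wh g\times\wh h$. The group $G$ acts faithfully on two factors of positive dimension, so it acts freely in codimension one on their product.

\step{Step 4. The map $\sigma$ is an isomorphism.}
By Zariski's main theorem, it suffices to show that $\theta\colon\wh Y\times\wh Z\to X$ is finite. A curve contracted by $\theta$ has the form $\{y\}\times\Gamma$. All curves $\{y'\}\times\Gamma$ are numerically equivalent to it, so they are contracted too. Then the subvariety $\theta(\wh Y\times\{z\})$ does not depend on $z\in\Gamma$. But it is the support of the cycle parametrized by the image of $z$ in $Z$. Only finitely many effective cycles have a given support and degree, and $Z\to\operatorname{Chow}(X)$ is finite. This is a contradiction.
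\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
The map $f^*$ acts on the line $\N^1(X)/\pi^*\N^1(Y)$ by a positive integer $q$. Since $\delta_f>\delta_g$, we have $q=\delta_f$, and $g^*-q$ is invertible. So $f^*$ has a rational eigenvector of the form $A+\pi^*B$ with eigenvalue $q$. A multiple of it is a $\pi$-ample Cartier divisor. The fibre $F$ is a klt Fano variety, so $\pi_1^{\mathrm{et}}(F_{\mathrm{reg}})$ is finite by \cite[Theorem 2]{Xu14}. Theorem \ref{thm:split} now gives (2) and (3).

For (1), keep the notation of the previous proof, and let $\wh H$ be the pullback of $H$ to $\wh Z$. The variety $\wh Z$ is isomorphic to a general fibre of $\pi$, so it is a klt Fano variety. On it, numerically equivalent $\Q$-Cartier divisors are $\Q$-linearly equivalent. Since $\rho(X)=\rho(Y)+1$, we get $-K_{\wh Z}\sim_\Q a\wh H$ for a rational $a>0$. Hence $R_{\wh h}\sim_\Q a(q-1)\wh H$. Since $\theta$ is quasi-\'etale, $\theta^*\Rh=\wh Y\times R_{\wh h}$. Pushing forward by $\theta$ gives
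\[\Rh\sim_\Q a(q-1)\,\varphi^*H.\]
This proves the first assertion of (1).

It follows that $f^*R_f\equiv qR_f$ if and only if $f^*\Rv\equiv q\Rv$. Since $\Rv\preceq C\pi^*H_Y$ and $q>\delta_g$, this holds if and only if $\Rv=0$. Finally, $\pi$ is equidimensional by (2). So $R_g=0$ implies $\Rv=0$, by Lemma \ref{lem:vertical}(3).
\end{proof}

\section{Proof of Corollary \ref{cor:ksc} and examples}\label{sec:examples}

\begin{proof}[Proof of Corollary \ref{cor:ksc}]
Dynamical degrees do not increase under equivariant dominant rational maps, and arithmetic degrees do not increase under equivariant surjective morphisms. We also have $\alpha_f(x)\le\delta_f$ by \cite{KS16,Mat20}. This settles the case $\delta_f=\delta_g$.

Suppose that $\delta_f>\delta_g$. Let $\varphi\colon X\to Z'$ be the $f$-Iitaka fibration of $\Rh$. By Theorem \ref{thm:fano}, it is a morphism onto a $\delta_f$-polarized base of positive dimension. Since $K_f(\Rh)\subset K_f(R_f)$, we get $\delta_{f|_Z}=\delta_f$.

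If $f$ and $\pi$ are defined over $\overline\Q$, so is $\varphi$. When $x$ has a dense orbit, $\varphi(x)$ is not preperiodic, so its canonical height is positive. Therefore $\alpha_f(x)\ge\alpha_{f|_{Z'}}(\varphi(x))=\delta_f$.
\end{proof}

\begin{example}[Log canonical fibres]\label{ex:lc}
Let $a\colon\mathcal A\to Y$ be a non-isotrivial abelian scheme over a smooth projective curve, for instance over a compact Shimura curve. Its Hodge bundle has degree $\lambda>0$. Let $L$ be a high power of a symmetric, rigidified, relatively ample line bundle, so that $[2]^*L\cong L^4$. Consider the relative projective cone
\[X=\operatorname{Proj}_Y\Bigl(\bigoplus_{j\ge0}a_*L^j\Bigr)[t],\qquad X_\infty=\{t=0\}.\]
Blowing up the vertex section gives $\PP_{\mathcal A}(\OO\oplus L)$. From this one sees that $\rho(X)=2$, that $K_X+X_\infty$ is pulled back from $Y$, and that the exceptional divisor has discrepancy $-1$. So $X\to Y$ is an extremal Fano contraction, and $X$ and its fibres are log canonical.

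The maps $[2]^*$ and $t\mapsto t^4$ define an endomorphism $f$ over the identity of $Y$. We have
\[f^*X_\infty=4X_\infty,\qquad R_f=3X_\infty,\qquad\delta_f=4>1=\delta_{f|_Y}.\]
For $j>0$, the bundle $a_*L^j$ has slope $-\lambda/2$ by Grothendieck--Riemann--Roch. It is semistable: after an \'etale base change, the theta group preserves its Harder--Narasimhan filtration and acts irreducibly on its fibres. So it has no nonzero section, and
\[\OO_f(R_f)=\bigoplus_{j\ge0}H^0(\mathcal A,L^j)=\C.\]
Thus the base of the $f$-Iitaka fibration of $R_f$ is a point.
\end{example}

\begin{example}[Equal dynamical degrees]\label{ex:equal}
Let $E$ be an elliptic curve, $Y=E\times E$ and $g=[2]$. The Poincar\'e bundle $L$ satisfies $g^*L\cong L^4$. So the fourth power map on the fibres defines an endomorphism $f$ of $X=\PP_Y(\OO\oplus L)$ over $g$, with $\delta_f=\delta_g=4$. We have $R_f=3(D_0+D_\infty)$ for the two standard sections, and $f^*R_f=4R_f$. Since $L$ has negative self-intersection, no nontrivial power of it has a nonzero section. Hence
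\[\OO_f(R_f)=\bigoplus_{j\in\Z}H^0(Y,L^j)=\C.\]
Again $Z$ is a point, and $r=1$ in Theorem \ref{thm:toric}.
\end{example}

\begin{example}[Question \ref{q1}]\label{ex:q1}
The endomorphism $(x,z)\mapsto(2x,z^2)$ of $E\times\PP^1$ has $Z=\PP^1$ and $\delta_{f|_Z}=2<4=\delta_f$. The product of Example \ref{ex:equal} with $z\mapsto z^2$ has the same invariants, although its ramification divisor has components of weight $\delta_f=4$. So the term $\delta_{f|_Y}$ cannot be dropped from Corollary \ref{cor:ksc}.
\end{example}

\end{document}
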